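\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\hgt}{\operatorname{ht}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Selberg's Identity for Kloosterman Sums on Split Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

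\begin{abstract}
We extend Selberg's identity for classical Kloosterman sums to all split semisimple groups and all Weyl elements. Its coefficients are the tensor product multiplicities of the dual group. As an application, we bound the sums of the longest Weyl element uniformly in both characters, and determine exactly which of them have no cancellation as the residue field grows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A Kloosterman sum depends on a modulus and on two characters, and in most applications all three vary.

For the classical sums, the dependence on the characters is described by the identity
\begin{equation}\label{eq-selberg}
S(m,n;c)=\sum_{d\mid(m,n,c)}d\,S\Big(\frac{mn}{d^2},1;\frac cd\Big).
\end{equation}
It was stated by Selberg \cite{Sel38}. Kuznetsov \cite{Kuz80} proved it from his trace formula and the multiplicativity of Hecke operators. The identity makes one character trivial to handle, and it accounts for the factor $(m,n,c)^{1/2}$ in the Weil bound. Elementary proofs were given by Matthes \cite{Mat90} and Xi \cite{Xi23}, among others. Nica \cite{Nic19} extended it to finite Frobenius rings, and Bykovskii and Ustinov \cite{BU20} found an analogue for three-dimensional Kloosterman sums.

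The sums in the Kuznetsov formula for $\GL_n$ go back to Bump, Friedberg and Goldfeld \cite{BFG88}, Friedberg \cite{Fri87} and Stevens \cite{Ste87}. Their symmetries and factorization properties were worked out in these papers and recently revisited by Bhattacharjee \cite{Bha26}. D\k{a}browski \cite{Dab93} and D\k{a}browski and Reeder \cite{DR98} treated general split groups. Power savings over the trivial bound are due to Blomer and Man \cite{BM24} and Linn \cite{Lin26} for $\GL_n$. Cai, Chai, Liu and Yang \cite{CCLY26} obtained them for the longest Weyl element of any split group, with the character fixed. To our knowledge, no analogue of \eqref{eq-selberg} has been given for these sums in general rank.

In this paper, we prove such an identity for every split semisimple group and every Weyl element. The common divisors of $m$ and $n$ are replaced by the irreducible constituents of a tensor product.

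Let $G$ be a split adjoint group of rank $r$ over a $p$-adic field $F$, with ring of integers $\CO$ and residue field of order $q$. The sums do not change under isogeny (Remark \ref{rmk-isogeny}). Let $B=AN$ be a Borel subgroup, $\overline N$ the opposite of $N$, and $K=G(\CO)$. Let $\psi$ be the unramified generic character of $N$ fixed in Section \ref{sec-notations}. The generic characters which are trivial on $N(\CO)$ are
\[
\psi_a(u)=\psi(aua^{-1}),\qquad a\in A^+ .
\]
Here $A^+$ is the set of $a\in A$ whose valuation $\ord(a)\in X_*(A)$ is dominant.

Let $g\in N_G(A)$ represent a Weyl element $w$, and put $N_w=N\cap g^{-1}\overline Ng$. Consider the finite set
\[
X(g)=\Big\{(u_1,u_2)\in N(\CO)\backslash N\times N_w/N_w(\CO)\ \Big|\ u_1gu_2\in K\Big\}.
\]
For $a,b\in A^+$, the Kloosterman sum is
\[
\Kl(a,b;g)=\sum_{(u_1,u_2)\in X(g)}\psi_a(u_1)\psi_b(u_2),
\]
provided that the compatibility condition
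\begin{equation}\label{eq-compatible}
\psi_a(gug^{-1})=\psi_b(u),\qquad u\in N\cap g^{-1}Ng,
\end{equation}
holds. Otherwise the sum is defined to be zero.

For a dominant $\lambda\in X_*(A)$, let $V_\lambda$ be the irreducible representation of the dual group $\widehat G$ with highest weight $\lambda$. Its dual is $V_{\lambda^*}$, where $\lambda^*=-w_0\lambda$. We write $c_{\lambda,\mu}^{\nu}$ for the multiplicity of $V_\nu$ in $V_\lambda\otimes V_\mu$, and set it equal to zero if $\nu$ is not dominant. Put $\hgt(\kappa)=\langle\rho,\kappa\rangle$, with $\rho$ the half sum of the positive roots.

Our main result is the following.

\begin{thm}\label{thm-selberg}
Let $a,b\in A^+$, with $\lambda=\ord(a)$ and $\mu=\ord(b)$. Let $g\in N_G(A)$ represent $w$, and put $b^w=gb^{-1}g^{-1}$. For each $\kappa\in X_*(A)$, choose any $d_\kappa\in A$ with $\ord(d_\kappa)=\kappa$. Then
\[
\Kl(a,b;g)=\sum_{\kappa}c_{\lambda,\mu^*}^{\lambda-w\mu-\kappa}\;q^{\hgt(\kappa)}\,\Kl\big(ab^wd_\kappa^{-1},1;d_\kappa g\big).
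\]
The sum is over the finitely many $\kappa$ for which the multiplicity is nonzero.
\end{thm}

We write this out for the longest element of $\SL_{r+1}(\BZ)$. Let $m,n\in(\BZ\setminus\{0\})^r$ and $c\in\BZ_{>0}^r$. Put $t_c=\operatorname{diag}(c_1,c_2/c_1,\dots,c_r/c_{r-1},1/c_r)$ and
\[
S(m,n;c)=\sum_{(u,u')}\exp\Big(2\pi\sqrt{-1}\sum_{i=1}^r\big(m_iu_{i,i+1}+n_iu'_{r+1-i,r+2-i}\big)\Big).
\]
Here $(u,u')$ runs over the pairs in $N(\BZ)\backslash N(\BQ)\times N(\BQ)/N(\BZ)$ with $ut_c^{-1}\dot w_0u'\in\SL_{r+1}(\BZ)$. For $d\in\BZ_{>0}^r$, consider the product of Littlewood--Richardson coefficients
\[
C(m,n;d)=\prod_pc_{\lambda_p,\mu_p}^{\lambda_p+\mu_p-\kappa_p},
\]
where $\lambda_p=\sum_iv_p(m_i)\omega_i^\vee$, $\mu_p=\sum_iv_p(n_i)\omega_i^\vee$ and $\kappa_p=\sum_iv_p(d_i)\alpha_i^\vee$.

\begin{cor}\label{cor-global}
With $d_0=d_{r+1}=1$ and $\mathbf 1=(1,\dots,1)$, we have
\[
S(m,n;c)=\sum_{d_1\mid c_1,\dots,d_r\mid c_r}C(m,n;d)\,d_1\cdots d_r\;S\bigg(\Big(\frac{m_in_id_{i-1}d_{i+1}}{d_i^2}\Big)_i,\mathbf 1;\Big(\frac{c_i}{d_i}\Big)_i\bigg).
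\]
The first argument on the right is integral whenever $C(m,n;d)\neq0$.
\end{cor}

For $r=1$, the Clebsch--Gordan rule shows that $C(m,n;d)$ is $1$ if $d\mid(m,n)$ and $0$ otherwise. This recovers \eqref{eq-selberg}. The case $r=2$ is illustrated in the Appendix.

As an application, we find a replacement for the factor $(m,n,c)^{1/2}$ in higher rank. For $t\in A$, write
\[
\Kl_0(a,b;t)=\Kl(a,b;t^{-1}\dot w_0).
\]
This sum vanishes unless $\beta=\ord(t)$ satisfies $\beta\geq0$ in the order defined by the positive coroots. Its trivial bound is $q^{\hgt(\beta)}$ times a polynomial in $\hgt(\beta)$ \cite{DR98}. For a dominant coweight $z=\sum_iz_i\omega_i^\vee$ put $\|z\|=\sum_iz_i$, and define
\begin{align*}
\sigma(\beta)&=\min\big\{\|z\|\ \big|\ z\text{ dominant},\ \beta\leq z+z^*\big\},\\
e(\lambda,\mu;\beta)&=\min\big\{\sigma(\beta-\kappa)\ \big|\ 0\leq\kappa\leq\beta,\ c_{\lambda,\mu^*}^{\lambda+\mu^*-\kappa}\neq0\big\}.
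\end{align*}

\begin{thm}\label{thm-bound}
Let $a,b\in A^+$ and $t\in A$ have valuations $\lambda$, $\mu$ and $\beta\geq0$. Let $L$ be the number of positive roots and $D=2L+2r$. Then the following hold.
\begin{enumerate}
\item $\big|\Kl_0(a,b;t)\big|\ll(1+\hgt\beta)^D\,q^{\hgt(\beta)-e(\lambda,\mu;\beta)/2}$.
\item $q^{-\hgt(\beta)}\,\Kl_0(a,b;t)=c_{\lambda,\mu^*}^{\lambda+\mu^*-\beta}+O\big((1+\hgt\beta)^Dq^{-1/2}\big)$.
\end{enumerate}
The implied constants depend only on the root system and on $|2|_F$.
\end{thm}

For $r=1$, part (1) is the Weil bound with its factor $(m,n,c)^{1/2}$, up to a power of the divisor function. We do not claim that its exponent is optimal in higher rank. Part (2) shows that it detects cancellation exactly. If $\lambda,\mu,\beta$ are fixed and $q\to\infty$ through odd values, then the sum is $o(q^{\hgt\beta})$ if and only if $e(\lambda,\mu;\beta)>0$. For $\PGL_n$, by the theorems of Klyachko \cite{Kly98} and Knutson and Tao \cite{KT99}, the sums without cancellation are therefore described by Horn's inequalities. A related geometric description of tensor product multiplicities is due to Goncharov and Shen \cite{GS15}.

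\begin{cor}\label{cor-bound}
Suppose that no prime divides all three of $m_1\cdots m_r$, $n_1\cdots n_r$ and $c_1\cdots c_r$. Put $k_j=\min(j,r+1-j)$. Then, uniformly in $m$ and $n$,
\[
S(m,n;c)\ll_{r,\varepsilon}\frac{(c_1\cdots c_r)^{1+\varepsilon}}{\max_jc_j^{1/(2k_j)}}\leq(c_1\cdots c_r)^{1-\frac1{2\lfloor(r+1)^2/4\rfloor}+\varepsilon}.
\]
\end{cor}

We outline the proofs. As in Kuznetsov's argument, the identity comes from the multiplication of Hecke operators, but we work locally and use no trace formula. A Kloosterman sum is an orbital integral of the convolution $1_{aK}*1_{Kb^{-1}}$. The orbital integral sees each factor only through its Whittaker transform (Lemma \ref{lem-factor}). By the Casselman--Shalika formula, the two factors have the same transforms as the spherical functions attached to $V_\lambda$ and $V_{\mu^*}$, up to scalars (Lemma \ref{lem-hecke}). Multiplying these functions gives Theorem \ref{thm-selberg}.

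The identity reduces Theorem \ref{thm-bound} to the case $b=1$. There we use Stevens' averaging over the torus \cite{Ste87}, which leads to a weighted count of points in $N/N(\CO)$. We evaluate this count by the Fourier-analytic method of \cite[Section 4]{CCLY26}, keeping track of the whole Iwasawa component and of the dependence on $q$ (Proposition \ref{prop-count}).

\section{Notations and conventions}\label{sec-notations}

We write $\fp=\varpi\CO$ for the maximal ideal of $\CO$, and $v$ and $|\cdot|$ for the normalized valuation and absolute value. Let $\psi_F$ be a character of $F$ which is trivial on $\CO$ and nontrivial on $\fp^{-1}$.

The group $G$ is split and adjoint. We fix a Chevalley model over $\BZ$ and identify algebraic groups with their $F$-points. Let $\Phi^+$ be the set of positive roots, $\alpha_1,\dots,\alpha_r$ the simple roots and $\omega_1^\vee,\dots,\omega_r^\vee$ the fundamental coweights. Since $G$ is adjoint, the $\omega_i^\vee$ form a basis of $\Lambda=X_*(A)$, and $a\mapsto(\alpha_i(a))_i$ is an isomorphism $A\to(F^\times)^r$. Let $\Lambda^+$ be the set of dominant coweights. We write $\kappa\leq\beta$ if $\beta-\kappa$ is a sum of positive coroots.

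The map $\ord:A\to\Lambda$ is given by $\langle\alpha,\ord(a)\rangle=v(\alpha(a))$. Put $\varpi^\lambda=\lambda(\varpi)$. The modulus character of $B$ is
\[
\delta(a)=\prod_{\alpha\in\Phi^+}|\alpha(a)|=q^{-2\hgt(\ord a)}.
\]
We fix an integral representative $\dot w_0$ of the longest Weyl element, and define $i^*$ by $\alpha_{i^*}=-w_0\alpha_i$.

Let $x_i:N\to F$ be the homomorphism given by the $\alpha_i$-coordinate. We put $\psi(u)=\psi_F(\sum_ix_i(u))$, so that
\[
\psi_a(u)=\psi_F\Big(\sum_i\alpha_i(a)x_i(u)\Big).
\]
The Haar measures on $G$, $N$, $N_w$ and $F^\times$ give volume one to the groups of integral points. For $f\in C_c^\infty(G)$, put $f^\vee(x)=f(x^{-1})$.

Let $\CH=C_c(K\backslash G/K)$, and let $\chi_\lambda$ be the character of $V_\lambda$. We denote by $H_\lambda\in\CH$ the function whose Satake transform is $\chi_\lambda$ (see \cite{Gro98}). Then
\begin{equation}\label{eq-satake}
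H_0=1_K,\qquad H_\lambda^\vee=H_{\lambda^*},\qquad H_\lambda*H_\mu=\sum_\nu c_{\lambda,\mu}^\nu H_\nu .
\end{equation}

For $\kappa\geq0$, the weight $\mu-\kappa$ occurs in $V_\mu$ with multiplicity at most the number of partitions of $\kappa$ into positive coroots. Hence
\begin{equation}\label{eq-mult}
c_{\lambda,\mu}^{\lambda+\mu-\kappa}\leq\dim V_\mu[\mu-\kappa]\leq(1+\hgt\kappa)^L .
\end{equation}
Both multiplicities vanish unless $\kappa\geq0$.

\begin{remark}\label{rmk-isogeny}
Let $G'\to G$ be a central isogeny of split groups. It identifies the maximal unipotent subgroups. It is a finite morphism over $\CO$, so an element of $G'(F)$ lies in $G'(\CO)$ if and only if its image lies in $K$. The Kloosterman sum on $G'$ attached to $g'$ is therefore the Kloosterman sum on $G$ attached to the image of $g'$.
\end{remark}

\section{The Whittaker transform}

Let $s$ be a point of the dual torus, and write $s^\beta$ for the value of $\beta\in\Lambda$ at $s$. The normalized spherical vector in the corresponding principal series is
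\[
f_s(u\varpi^\beta k)=q^{-\hgt(\beta)}s^\beta,\qquad u\in N,\ k\in K.
\]
If $|s^{\alpha_i^\vee}|<1$ for all $i$, then the Jacquet integral
\[
W_s(x)=\int_Nf_s(\dot w_0ux)\psi(u)^{-1}du
\]
converges absolutely. It satisfies $W_s(uxk)=\psi(u)W_s(x)$ and
\begin{equation}\label{eq-eigen}
\int_GH_\lambda(x)W_s(x)dx=\chi_\lambda(s)W_s(1).
\end{equation}

\begin{thm}[Casselman--Shalika {\cite[Theorem 5.4]{CS80}}]\label{thm-cs}
For $s$ as above, $W_s(a)=0$ if $a\in A\setminus A^+$. If $a\in A^+$ and $\lambda=\ord(a)$, then
\[
W_s(a)=\delta(a)^{1/2}\chi_\lambda(s)\prod_{\gamma\in\Phi^+}\big(1-q^{-1}s^{\gamma^\vee}\big).
\]
\end{thm}

\begin{defn}[The Whittaker transforms]
For $f\in C_c^\infty(G)$, put
\[
Pf(x)=\int_Nf(ux)\psi(u)du,\qquad P'f(x)=\int_Nf(xu)\psi(u)du.
\]
\end{defn}

A change of variables gives
\begin{equation}\label{eq-conv}
P(f_1*f_2)=(Pf_1)*f_2,\qquad P'(f_1*f_2)=f_1*(P'f_2).
\end{equation}
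The next lemma is the form of Theorem \ref{thm-cs} found by Frenkel, Gaitsgory, Kazhdan and Vilonen \cite{FGKV98}. We include the proof to fix the normalizations.

\begin{lem}\label{lem-hecke}
Let $a\in A^+$ and $\lambda=\ord(a)$. Then
\[
P1_{aK}=\delta(a)^{1/2}PH_\lambda,\qquad P'1_{Ka^{-1}}=\delta(a)^{1/2}P'H_{\lambda^*}.
\]
\end{lem}

\begin{proof}
Put $f=1_{aK}-\delta(a)^{1/2}H_\lambda$. By \eqref{eq-eigen} and Theorem \ref{thm-cs}, we have $\int_Gf(x)W_s(x)dx=0$. By the Iwasawa decomposition, this integral equals
\[
\sum_{\mu\in\Lambda}\delta(\varpi^\mu)^{-1}Pf(\varpi^\mu)W_s(\varpi^\mu)=W_s(1)\sum_{\mu\in\Lambda^+}\delta(\varpi^\mu)^{-1/2}Pf(\varpi^\mu)\chi_\mu(s).
\]
The sum is finite, $W_s(1)\neq0$, and $s$ ranges over a nonempty open set. The characters $\chi_\mu$ are linearly independent, so $Pf(\varpi^\mu)=0$ for all $\mu\in\Lambda^+$.

If $\mu$ is not dominant, then $\psi$ is nontrivial on $\varpi^\mu N(\CO)\varpi^{-\mu}$. Since $Pf(uxk)=\psi(u)^{-1}Pf(x)$, we get $Pf(\varpi^\mu)=0$ in this case too. Thus $Pf=0$.

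The same argument applies with $\psi^{-1}$ in place of $\psi$. Since
\[
P'(f^\vee)(x)=\int_Nf(ux^{-1})\psi(u)^{-1}du,
\]
we obtain $P'(f^\vee)=0$. By \eqref{eq-satake}, this is the second identity.
\end{proof}

\section{The proof of Theorem \ref{thm-selberg}}

Let $h\in N_G(A)$ represent $w$, and put $N^w=N\cap h^{-1}Nh$. We call $h$ \emph{relevant} if $\psi(huh^{-1})=\psi(u)$ for all $u\in N^w$.

\begin{defn}[The Kloosterman integral]
For relevant $h$ and $f\in C_c^\infty(G)$, put
\[
I(h,f)=\int_{N_w}\int_Nf(u_1hu_2)\psi(u_1)\psi(u_2)\,du_1\,du_2 .
\]
\end{defn}

The set $NhN$ is closed in $G$, being an orbit of a unipotent group on an affine variety. The map $(u_1,u_2)\mapsto u_1hu_2$ is a homeomorphism from $N\times N_w$ onto it. The integrand therefore has compact support.

\begin{lem}\label{lem-factor}
Let $h$ be relevant. If $Pf=0$ or $P'f=0$, then $I(h,f)=0$.
\end{lem}

\begin{proof}
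The inner integral is $Pf(hu_2)\psi(u_2)$, which settles the first case.

For the second, put $N'=N\cap h\overline Nh^{-1}$. We have $N=N'\cdot hN^wh^{-1}$ and $N=N^w\cdot N_w$. In each decomposition, the product of the Haar measures of the factors is a Haar measure on $N$. Write $u_1=u'hyh^{-1}$ with $u'\in N'$ and $y\in N^w$. Since $h$ is relevant,
\[
u_1hu_2=u'h(yu_2),\qquad\psi(u_1)\psi(u_2)=\psi(u')\psi(yu_2).
\]
So $I(h,f)$ is a constant multiple of $\int_{N'}P'f(u'h)\psi(u')du'$.
\end{proof}

\begin{prop}\label{prop-orbital}
Keep the notation of Theorem \ref{thm-selberg}, and put $h=agb^{-1}=ab^wg$. Then \eqref{eq-compatible} holds if and only if $h$ is relevant. In that case,
\[
\delta(ab^w)^{1/2}\,\Kl(a,b;g)=I(h,H_\lambda*H_{\mu^*}).
\]
\end{prop}

\begin{proof}
The element $b$ normalizes $N^w$. Replacing $u$ by $bub^{-1}$ in the definition of relevance gives \eqref{eq-compatible}.

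Suppose that $h$ is relevant. We compute $I(h,f)$ for $f=1_{aKb^{-1}}=1_{aK}*1_{Kb^{-1}}$ in two ways. First,
\[
f(u_1hu_2)=1_K\big(a^{-1}u_1a\cdot g\cdot b^{-1}u_2b\big).
\]
Substituting $au_1a^{-1}$ for $u_1$ and $bu_2b^{-1}$ for $u_2$, we obtain
\begin{equation}\label{eq-first}
I(h,f)=\delta(a)\delta_w(b)\Kl(a,b;g),\qquad\delta_w(b)=\prod_{\alpha>0,\ w\alpha<0}|\alpha(b)|.
\end{equation}

Next, by Lemma \ref{lem-hecke} and \eqref{eq-conv}, the functions $f$ and $\delta(a)^{1/2}H_\lambda*1_{Kb^{-1}}$ have the same image under $P$. Likewise $H_\lambda*1_{Kb^{-1}}$ and $\delta(b)^{1/2}H_\lambda*H_{\mu^*}$ have the same image under $P'$. Two applications of Lemma \ref{lem-factor} give
\begin{equation}\label{eq-second}
I(h,f)=\delta(a)^{1/2}\delta(b)^{1/2}I(h,H_\lambda*H_{\mu^*}).
\end{equation}

Finally, $\delta(gbg^{-1})=\prod_{w\alpha>0}|\alpha(b)|=\delta(b)\delta_w(b)^{-2}$. Hence $\delta(b^w)^{1/2}=\delta(b)^{-1/2}\delta_w(b)$, and the proposition follows by comparing \eqref{eq-first} with \eqref{eq-second}.
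\end{proof}

\begin{proof}[The proof of Theorem \ref{thm-selberg}]
Put $a_\kappa=ab^wd_\kappa^{-1}$ and $\nu=\ord(a_\kappa)=\lambda-w\mu-\kappa$. Only dominant $\nu$ occur in the sum. The triples $(a,b;g)$ and $(a_\kappa,1;d_\kappa g)$ give the same element $h=ab^wg$. If $h$ is not relevant, all the Kloosterman sums in the theorem are zero.

If $h$ is relevant, Proposition \ref{prop-orbital} applied to the second triple gives
\[
I(h,H_\nu)=\delta(a_\kappa)^{1/2}\Kl(a_\kappa,1;d_\kappa g)=\delta(ab^w)^{1/2}q^{\hgt(\kappa)}\Kl(a_\kappa,1;d_\kappa g).
\]
Applied to the first triple, together with \eqref{eq-satake}, it gives
\[
\delta(ab^w)^{1/2}\Kl(a,b;g)=\sum_\nu c_{\lambda,\mu^*}^\nu I(h,H_\nu).
\]
These two formulas prove the theorem.
\end{proof}

For $w=w_0$, condition \eqref{eq-compatible} is empty. Write $b^*=b^{w_0}$, so that $\alpha_i(b^*)=\alpha_{i^*}(b)$ and $\ord(b^*)=\mu^*$. The theorem becomes
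\begin{equation}\label{eq-long}
\Kl_0(a,b;t)=\sum_{\kappa\geq0}c_{\lambda,\mu^*}^{\lambda+\mu^*-\kappa}\,q^{\hgt(\kappa)}\,\Kl_0\big(ab^*d_\kappa^{-1},1;td_\kappa^{-1}\big).
\end{equation}

\begin{proof}[The proof of Corollary \ref{cor-global}]
Take $G=\PGL_{r+1}$. Choose the characters of the fields $\BQ_p$ so that their product on $\BQ$ is $x\mapsto\exp(2\pi\sqrt{-1}x)$. Define $a,b\in A(\BQ)$ by $\alpha_i(a)=m_i$ and $\alpha_{i^*}(b)=n_i$. By strong approximation, $N(\BQ)/N(\BZ)$ is the restricted product of the sets $N(\BQ_p)/N(\BZ_p)$, and similarly on the other side. With Remark \ref{rmk-isogeny}, this gives
\begin{equation}\label{eq-euler}
S(m,n;c)=\prod_p\Kl_{0,p}(a,b;t_c),
\end{equation}
where $\Kl_{0,p}$ is the sum over $\BQ_p$.

Apply \eqref{eq-long} to each factor. Only the terms with $0\leq\kappa_p\leq\ord_p(t_c)$ contribute, since a sum whose modulus has valuation not $\geq0$ is empty (see \cite{DR98} or Proposition \ref{prop-count}(1) below). Since $t_c=\prod_i\alpha_i^\vee(c_i)$, such families $(\kappa_p)_p$ correspond to the vectors $d$ with $d_i\mid c_i$.

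The proof of Theorem \ref{thm-selberg} shows that each term of \eqref{eq-long} is independent of the choice of $d_\kappa$. In the term belonging to $d$, we may thus take $d_{\kappa_p}=t_d$ at every prime. We have
\[
\alpha_i\big(ab^*t_d^{-1}\big)=m_in_id_{i-1}d_{i+1}d_i^{-2},\qquad\prod_pp^{\hgt(\kappa_p)}=d_1\cdots d_r .
\]
The first quantity is an integer when $C(m,n;d)\neq0$, because each $\lambda_p+\mu_p-\kappa_p$ is then dominant. Using \eqref{eq-euler} once more, we obtain the corollary.
\end{proof}

\section{The counting problem}

From now on, $w=w_0$. For $\beta\in\Lambda$, put
\[
Y(\beta)=\big\{u\in N/N(\CO)\ \big|\ \dot w_0u\in N\varpi^\beta K\big\}.
\]
Let $\ord(t)=\beta$. For a given $u_2$, there exists $u_1$ with $u_1t^{-1}\dot w_0u_2\in K$ if and only if $u_2\in Y(\beta)$, and $u_1$ is then unique in $N(\CO)\backslash N$. So the second projection is a bijection
\begin{equation}\label{eq-bijection}
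X(t^{-1}\dot w_0)\longrightarrow Y(\beta).
\end{equation}
In particular, $Y(\beta)$ is finite.

\begin{lem}\label{lem-sigma}
Let $z\in\Lambda^+$ and $\gamma_1,\dots,\gamma_k\in\Phi^+$. If $\beta\leq z+z^*+\gamma_1^\vee+\dots+\gamma_k^\vee$, then $\sigma(\beta)\leq\|z\|+k$. Moreover, $1\leq\sigma(\beta)\leq\hgt(\beta)$ for every nonzero $\beta\geq0$.
\end{lem}

\begin{proof}
Let $\gamma\in\Phi^+$, and let $\alpha_i$ belong to the same irreducible component. The representation $V_{\omega_i^\vee}\otimes V_{\omega_{i^*}^\vee}$ contains the adjoint representation of the corresponding simple factor of $\widehat G$. So $\gamma^\vee$ is one of its weights, and $\gamma^\vee\leq\omega_i^\vee+\omega_{i^*}^\vee$. This proves the first assertion. Writing $\beta$ as a sum of $\hgt(\beta)$ simple coroots, we get $\sigma(\beta)\leq\hgt(\beta)$. Finally, $\sigma(\beta)=0$ forces $\beta\leq0$.
\end{proof}

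\begin{lem}\label{lem-J}
Let $b\in A^+$ and $z=\ord(b)$. The sum $\sum_{u\in Y(\beta)}\psi_b(u)^{-1}$ depends only on $\beta$ and $z$; denote it by $J_\beta(z)$. We have $J_0(z)=1$, and $J_\beta(z)=0$ unless $\beta\geq0$. For $\beta\geq0$,
\[
|J_\beta(z)|\leq2^L(1+\hgt\beta)^L\,q^{\hgt(\beta)-\max(0,\,\sigma(\beta)-\|z\|)}.
\]
\end{lem}

\begin{proof}
Substitute $bub^{-1}$ for $u$ in the integral defining $W_s(b)$. Since $\dot w_0b=(b^*)^{-1}\dot w_0$, we get
\[
W_s(b)=\delta(b)^{1/2}s^{-z^*}\int_Nf_s(\dot w_0u)\psi_b(u)^{-1}du .
\]
By Theorem \ref{thm-cs}, it follows that
\[
\sum_{\beta\in\Lambda}q^{-\hgt(\beta)}s^\beta\sum_{u\in Y(\beta)}\psi_b(u)^{-1}=s^{z^*}\chi_z(s)\prod_{\gamma\in\Phi^+}\big(1-q^{-1}s^{\gamma^\vee}\big).
\]
For $T\subset\Phi^+$, put $\beta_T=\beta-\sum_{\gamma\in T}\gamma^\vee$. Comparing coefficients, we find
\[
J_\beta(z)=q^{\hgt(\beta)}\sum_{T\subset\Phi^+}(-q)^{-|T|}\dim V_z[\beta_T-z^*].
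\]
The weights of $V_z$ lie between $-z^*$ and $z$, so a nonzero term has $0\leq\beta_T\leq z+z^*$. This gives the vanishing statement and the value of $J_0(z)$. By Lemma \ref{lem-sigma}, a nonzero term also has $|T|\geq\sigma(\beta)-\|z\|$. Its multiplicity equals $\dim V_{z^*}[z^*-\beta_T]$, which is at most $(1+\hgt\beta)^L$ by \eqref{eq-mult}.
\end{proof}

We now pass from character sums to counting by averaging over the characters, as in \cite[Section 4]{CCLY26}.

\begin{prop}\label{prop-count}
The following hold.
\begin{enumerate}
\item The set $Y(\beta)$ is empty unless $\beta\geq0$, and $Y(0)$ consists of the trivial coset.
\item For $\beta\geq0$, with an implied constant depending only on the root system,
\[
\sum_{u\in Y(\beta)}\prod_{i=1}^r\max(1,|x_i(u)|)^{-1/2}\ll(1+\hgt\beta)^{L+r}\,q^{\hgt(\beta)-\sigma(\beta)/2}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Identify $\Lambda^+$ with $\BZ_{\geq0}^r$. For $y\in\BZ_{\geq0}^r$, let $B_y$ be the number of $u\in Y(\beta)$ with $x_i(u)\in\fp^{-y_i}$ for all $i$. For $j\geq0$ and $x\in F$, averaging $\psi_F(-\xi x)$ over $\xi\in\fp^j$ gives
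\[
1_{\fp^{-j}}(x)=(1-q^{-1})\sum_{l\geq j}q^{j-l}\int_{\CO^\times}\psi_F(-\varpi^lkx)\,d^\times k .
\]
Taking the product over $i$ and summing over $Y(\beta)$, we obtain
\begin{equation}\label{eq-fourier}
B_y=(1-q^{-1})^r\sum_{z:\ z_i\geq y_i}q^{\|y\|-\|z\|}J_\beta(z).
\end{equation}

(1) If all $y_i$ are large, then $B_y=|Y(\beta)|$. By \eqref{eq-fourier} and Lemma \ref{lem-J}, this number is $0$ unless $\beta\geq0$, and it is $1$ for $\beta=0$. The trivial coset lies in $Y(0)$ because $\dot w_0\in K$.

(2) We have $\max(1,|x|)^{-1/2}\leq\sum_{j\geq0}q^{-j/2}1_{\fp^{-j}}(x)$. Also $\sum_{j=0}^lq^{j/2}\leq4q^{l/2}$. By \eqref{eq-fourier}, the sum in (2) is therefore at most
\[
\sum_yq^{-\|y\|/2}B_y\leq\sum_zq^{-\|z\|}|J_\beta(z)|\sum_{y:\ y_i\leq z_i}q^{\|y\|/2}\leq4^r\sum_zq^{-\|z\|/2}|J_\beta(z)|.
\]
Write $\sigma=\sigma(\beta)$. There are at most $(1+k)^{r-1}$ coweights $z\in\Lambda^+$ with $\|z\|=k$, and
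\[
\frac k2+\max(0,\sigma-k)=\frac\sigma2+\frac{|k-\sigma|}2 .
\]
By Lemma \ref{lem-J} and $q\geq2$, the last sum over $z$ is
\[
\ll(1+\hgt\beta)^Lq^{\hgt(\beta)-\sigma/2}\sum_{k\geq0}(1+k)^{r-1}2^{-|k-\sigma|/2}.
\]
The sum over $k$ is $O((1+\sigma)^{r-1})$, and $\sigma\leq\hgt(\beta)$.
\end{proof}

\begin{remark}
The coefficients in \eqref{eq-long} are the only possible ones. Indeed, let $\tau,\nu\in\Lambda^+$. By Propositions \ref{prop-orbital} and \ref{prop-count}(1), the integral $I(\varpi^\tau\dot w_0,H_\nu)$ vanishes unless $\tau\leq\nu$, and it is nonzero for $\tau=\nu$. So the functions $h\mapsto I(h,H_\nu)$ on $A\dot w_0$ are linearly independent.
\end{remark}

\section{The proof of Theorem \ref{thm-bound}}

We need the classical estimate of Sali\'e \cite{Sal32} and Weil \cite{Wei48}, with a constant which is uniform in $F$.

\begin{lem}\label{lem-weil}
For $x,y\in F$, with an implied constant depending only on $|2|$,
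\[
\int_{\CO^\times}\psi_F(xk+yk^{-1})\,d^\times k\ll\max(1,|x|,|y|)^{-1/2}.
\]
\end{lem}

\begin{proof}
Let the maximum be $q^j$. The case $j=0$ is trivial. For $j=1$, Weil's theorem bounds the integral by $2q^{1/2}/(q-1)$.

Let $j\geq2$ and $l=\lfloor j/2\rfloor$. By symmetry, we may assume $|y|=q^j$. Replace $k$ by $k(1+\xi)$ and average over $\xi\in\fp^{j-l}$. Only those $k$ with $(x/y)k^2\equiv1\bmod\fp^l$ contribute. If there are any, they form a coset of $\{k\mid k^2\equiv1\bmod\fp^l\}$, which has volume at most $4|2|^{-1}q^{-l}$. This suffices if $j$ is even. It also suffices if $p=2$, since then $q\leq|2|^{-1}$.

If $j$ and $p$ are odd, these $k$ form at most two cosets $k_0(1+\fp^l)$. For $k=k_0(1+\xi)$, the phase is congruent modulo $\CO$ to a constant plus $(xk_0-yk_0^{-1})\xi+yk_0^{-1}\xi^2$. The average over $\xi\in\fp^l$ is a normalized quadratic Gauss sum, which gives the missing factor $q^{-1/2}$.
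\end{proof}

\begin{prop}\label{prop-one}
Let $a\in A^+$, $t\in A$ and $\beta=\ord(t)$. Then $\Kl_0(a,1;t)$ vanishes unless $\beta\geq0$, and it equals $1$ if $\beta=0$. For $\beta\geq0$, uniformly in $a$,
\[
\Kl_0(a,1;t)\ll(1+\hgt\beta)^{L+r}\,q^{\hgt(\beta)-\sigma(\beta)/2}.
\]
\end{prop}

\begin{proof}
The first two assertions follow from \eqref{eq-bijection} and Proposition \ref{prop-count}(1).

For the bound, we use Stevens' torus action. Put $g=t^{-1}\dot w_0$. For $k\in A(\CO)$, put $k'=g^{-1}kg\in A(\CO)$. The map
\[
(u_1,u_2)\longmapsto\big(ku_1k^{-1},k'u_2k'^{-1}\big)
\]
replaces $u_1gu_2$ by $k(u_1gu_2)k'^{-1}$, so it permutes $X(g)$. We have $\alpha_{i^*}(k')=\alpha_i(k)^{-1}$, and the $\alpha_i(k)$ range independently over $\CO^\times$. Averaging over $k$ gives
\[
\Kl_0(a,1;t)=\sum_{(u_1,u_2)\in X(g)}\ \prod_{i=1}^r\int_{\CO^\times}\psi_F\big(\alpha_i(a)x_i(u_1)k_i+x_{i^*}(u_2)k_i^{-1}\big)\,d^\times k_i .
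\]
By Lemma \ref{lem-weil}, the product is $\ll\prod_i\max(1,|x_i(u_2)|)^{-1/2}$. We conclude by \eqref{eq-bijection} and Proposition \ref{prop-count}(2).
\end{proof}

\begin{proof}[The proof of Theorem \ref{thm-bound}]
By Proposition \ref{prop-one}, only the terms with $0\leq\kappa\leq\beta$ contribute to \eqref{eq-long}. There are at most $(1+\hgt\beta)^r$ of them. By \eqref{eq-mult} and Proposition \ref{prop-one}, the term belonging to $\kappa$ is
\[
\ll(1+\hgt\beta)^{2L+r}\,q^{\hgt(\beta)-\sigma(\beta-\kappa)/2},
\]
and it vanishes unless $c_{\lambda,\mu^*}^{\lambda+\mu^*-\kappa}\neq0$. This proves (1).

The term with $\kappa=\beta$ is exactly $c_{\lambda,\mu^*}^{\lambda+\mu^*-\beta}q^{\hgt(\beta)}$. Every other term has $\sigma(\beta-\kappa)\geq1$ by Lemma \ref{lem-sigma}. This proves (2).
\end{proof}

\begin{proof}[The proof of Corollary \ref{cor-bound}]
In type $A_r$, we have $\omega_i^\vee+\omega_{i^*}^\vee=\sum_j\min(k_i,k_j)\alpha_j^\vee$. Hence, for $\beta=\sum_j\beta_j\alpha_j^\vee\geq0$,
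\[
\sigma(\beta)=\max_j\lceil\beta_j/k_j\rceil .
\]
In \eqref{eq-euler}, the factors at $p\nmid c_1\cdots c_r$ equal $1$. At every other prime, one of $\lambda_p$ and $\mu_p$ is zero. So only $\kappa=0$ occurs in the definition of $e$, and $e=\sigma(\ord_pt_c)\geq v_p(c_j)/k_j$ for each $j$.

Now multiply the bounds of Theorem \ref{thm-bound}(1). The constants and the polynomial factors contribute at most a fixed power of the number of divisors of $c_1\cdots c_r$. This gives the first estimate. The second follows from $\sum_jk_j=\lfloor(r+1)^2/4\rfloor$.
\end{proof}

\appendix

\section{The group $\SL_3$}

We check Corollary \ref{cor-global} directly for $r=2$ and $c=(p,p)$. Let $R(x)$ be $p-1$ if $p\mid x$ and $-1$ otherwise. The explicit form of the sum in \cite{BFG88} gives
\[
S\big(m,n;(p,p)\big)=R(m_1)R(n_2)+R(m_2)R(n_1)+p-1.
\]
If one modulus is $1$, the sum is a classical Kloosterman sum. We write $V_{ij}$ for the representation of highest weight $i\omega_1^\vee+j\omega_2^\vee$.

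Take $m=(p,1)$ and $n=(1,p)$. The sum equals $p^2-p+1$. Since $V_{10}\otimes V_{01}=V_{11}\oplus V_{00}$, the corollary gives
\[
S\big((p,p),\mathbf 1;(p,p)\big)+p^2S(\mathbf 1,\mathbf 1;\mathbf 1)=(1-p)+p^2 .
\]
There is no cancellation in this example, although $(m_i,n_i,c_i)=1$ for both $i$.

Take $m=n=(p,p)$. The sum equals $2p^2-3p+1$. We have
\[
V_{11}\otimes V_{11}=V_{22}\oplus V_{03}\oplus V_{30}\oplus V_{11}^{\oplus2}\oplus V_{00},
\]
where the summands correspond to $d=(1,1)$, $(p,1)$, $(1,p)$, $(p,p)$ and $(p^2,p^2)$. The last one does not divide $c$. The other four contribute
\[
(1-p)-p-p+2p^2=2p^2-3p+1 .
\]

\end{document}
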